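# Shamir's scheme is leakage resilient at every constant rate, and prime-field Reed–Solomon codes are hard to repair

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Reed–Solomon code of any constant rate over a prime field, with arbitrary evaluation points, equidistributes in every product set whose sides have density at least $n^{-c}$. It follows that Shamir's scheme at any constant threshold rate withstands $\Omega(\log n)$ bits of arbitrary, even adaptive, leakage per share. This proves the conjecture of Benhamouda, Degwekar, Ishai and Rabin for Shamir's scheme, with the optimal order of leakage. It also follows that every scheme that repairs one symbol, linear or not, needs $\Omega(n\log n)$ bits. We show that leakage resilience can fail for general MDS codes over prime fields.

## 1. Introduction

Let $\varphi$ be a polynomial of degree less than $k$, and let node $i\in[n]$ store $\varphi(a_i)$. How much must the nodes communicate to reveal another value $\varphi(a_0)$?

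Over extension fields, very little. Guruswami and Wootters [GW] and Dau and Milenkovic [DM] repair full-length codes over $\mathbb F_{2^t}$, at any fixed rate below 1, with $O(1)$ bits per node. The paper [DM] asks for the optimal repair bandwidth of all full-length Reed–Solomon codes. Prime fields have no proper subfields, so the linear theory does not apply to them. Nonlinear schemes do save bandwidth there at vanishing rates [CT, CSTW].

Benhamouda, Degwekar, Ishai and Rabin [BDIR] observed that a repair scheme is a leakage attack on Shamir's secret sharing. They conjectured that over prime fields, at every constant rate $k/n>0$, one bit from each share reveals essentially nothing about the secret $\varphi(a_0)$.

### Previous results

* One-bit resilience was proved at rate $0.907$ in [BDIR]. A series of improvements reached $0.69$ [KK] and $0.668$ (Kasser; see [N]).
* Nguyen [N] and Sun and Wootters [SW] went slightly below $1/2$. The best threshold for arbitrary evaluation points is $0.489$, due to Zhang, Wang and Kong [ZWK].
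* Resilience to $\Omega(\log n)$ bits per share was known at fixed rates above $1/2$ [N].
* Equidistribution in product sets with sides of constant density at least $\mu$ was known when the rate $R$ satisfies $R>1/2$, or $R+\mu>1$, or $R,\mu>1/2-\delta$ for a small absolute $\delta$ [SW].
* For *random* evaluation points, all constant rates were reached by Hwang, Maji, Shkredov and Ye for one-bit leakage (see [SW]), and by [SW] for equidistribution over very large fields.

### New results

**Theorem 1 (equidistribution).** For every $\alpha\in(0,1]$ there is $c>0$ such that the following holds for large $n$. Let $p\ge n$ be prime, let $a_1,\dots,a_n\in\mathbb F_p$ be distinct, and let $k\ge\alpha n$. Let $A_i\subseteq\mathbb F_p$ have densities $\mu_i\ge\mu\ge n^{-c}$. For a uniformly random polynomial $\varphi$ of degree less than $k$,
$$\left|\frac{\Pr[\varphi(a_i)\in A_i\text{ for all }i]}{\mu_1\cdots\mu_n}-1\right|\le \exp(-c\mu^2n).$$

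In particular, every such instance of the Optimal Polynomial Intersection problem has a perfect solution. This answers the existential part of the question on that problem in [SW].

**Theorem 2 (leakage resilience).** For every $\alpha\in(0,1]$ there are $c,C>0$ such that the following holds for large $n$. Let $p>n$ be prime, let $a_0,\dots,a_n\in\mathbb F_p$ be distinct, let $k\ge\alpha n$, and let $1\le m\le c\log_2n$. Choose $\varphi$ uniformly among the polynomials of degree less than $k$ with a given secret $\varphi(a_0)$, and give $\varphi(a_i)$ to party $i$. Suppose the parties run any protocol, possibly interactive and randomized, that communicates at most $mn$ bits in total. Then the transcript distributions for any two secrets have statistical distance at most
$$\exp(-2^{-Cm}n)\le\exp(-\sqrt n).$$

The non-interactive case $m=1$ is the conjecture of [BDIR]. The order $\log n$ is optimal, by an attack of Boudgoust and Simkin that uses $\log_2k+O(1)$ bits per share (see [N]).

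**Corollary 3 (repair).** In the setting of Theorem 2, every scheme that recovers $\varphi(a_0)$ with probability at least $1/2$ communicates $\Omega_\alpha(n\log n)$ bits in the worst case. If also $k\le n$ and $p\le n^{O(1)}$, as for full-length codes, then downloading $k$ whole symbols is optimal up to a constant factor.

The conjecture has also been posed for MDS codes in general (see [N, footnote 3]). In that generality it fails, at least over exponentially large primes.

**Proposition 4.** There is $\alpha_0>0$ such that, for large $N$ and every prime $p>N2^N$, some $[N,\lfloor\alpha_0N\rfloor]$ MDS code over $\mathbb F_p$ has the following property. The top bit $\lfloor 2y/p\rfloor$ of a certain coordinate $y$ of a random codeword can be predicted, with probability at least $0.9$, from the top bits of the other coordinates.

### Method

Below rate $1/2$, linear Fourier analysis no longer controls the averages $\mathbb E\prod_i f_i(\varphi(a_i))$, because the values $\varphi(a_i)$ satisfy relations of higher degree. We show that polynomial phases are the only obstructions, and that few tuples of them matter.

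The proof is an induction on $n/k$. A Cauchy–Schwarz step shortens the code and replaces each $f_i$ by a multiplicative derivative. To undo the derivative we prove a sum-product type rigidity lemma (Section 6). That lemma rests on a list-recovery bound for rational functions (Section 3), which extends the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ]. We do not compute the constants.

## 2. Notation and cited tools

Write $\mathbb F=\mathbb F_p$ and $e(x)=\exp(2\pi ix/p)$. The points $a_1,\dots,a_n\in\mathbb F$ are distinct, so $p\ge n$. "Large $n$" refers to a threshold that depends only on the fixed constants. Norms on $\mathbb F$ use the uniform probability measure.

For $\varphi$ uniform of degree less than $k$, put $\varphi_i=\varphi(a_i)$ and
$$\Lambda(f)=\mathbb E_\varphi\prod_{i=1}^nf_i(\varphi_i).$$
Any $k$ of the $\varphi_i$ are independent and uniform. Let $\mathcal P_d$ be the set of polynomials of degree at most $d$ with zero constant term. Define
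$$\hat f(P)=\mathbb E_xf(x)e(-P(x)),\qquad \|f\|_{(d)}=\max_{P\in\mathcal P_d}|\hat f(P)|.$$

We use four standard results. For the second and third, see [TV].

* **Weil's bound** [LN]. If $P$ is nonconstant of degree at most $d<p$, then $|\mathbb E_xe(P(x))|\le d/\sqrt p$.
* **Balog–Szemerédi–Gowers.** Suppose $x_1-x_2=x_3-x_4$ has at least $|\Gamma|^3/K$ solutions in a finite subset $\Gamma$ of an abelian group, where $K\ge2$. Then some $\Gamma'\subseteq\Gamma$ has $|\Gamma'|\ge K^{-O(1)}|\Gamma|$ and $|\Gamma'-\Gamma'|\le K^{O(1)}|\Gamma|$.
* **Plünnecke–Ruzsa and Ruzsa's triangle inequality.** If $|\Gamma-\Gamma|\le K|\Gamma|$, then the iterated sumsets satisfy $|a\Gamma-b\Gamma|\le K^{a+b}|\Gamma|$. Also $|B||X-Y|\le|X-B||B-Y|$ for all finite $B,X,Y$.
* **Zero patterns** [RBG]. Over any field, $M$ polynomials of degree at most $\Delta$ in $s$ variables have at most $\binom{M\Delta+s}{s}$ patterns of vanishing.

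**Lemma 5.** For $S\subseteq\mathcal P_d$, the Gram matrix of $\{e(P):P\in S\}$ has norm at most $1+d|S|/\sqrt p$. If $\eta>0$ and $\eta^2\ge2d\|f\|_2^2/\sqrt p$, then at most $2\|f\|_2^2/\eta^2$ polynomials $P\in\mathcal P_d$ have $|\hat f(P)|\ge\eta$.

*Proof.* The first claim follows from Weil's bound. For the set $S$ of large coefficients it gives
$$|S|\eta^2\le(1+d|S|/\sqrt p)\|f\|_2^2\le\|f\|_2^2+|S|\eta^2/2.\qquad∎$$

## 3. List recovery for rational functions

Whenever we assert something about a value $\rho(a)$ of a rational function, this includes that $\rho$ has no pole at $a$.

**Proposition 6.** For each $\kappa\in(0,1/2)$ there is $c>0$ such that the following holds for large $n$. Let $D_1,D_2\ge0$ be integers with $D_1+D_2\le(1-2\kappa)n$, and let $\mathcal Y_i\subseteq\mathbb F$ have size at most $n^c$. Then at most $\exp(n^{1/3})$ functions $\rho=u/v$ with $\deg u\le D_1$ and $\deg v\le D_2$ satisfy $\rho(a_i)\in\mathcal Y_i$ for at least $(1-\kappa)n$ indices.

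For polynomials, the interpolation idea is from [BCPZZ], the use of differential equations goes back to [K], and bounds independent of $p$ appear in [J, N]. To handle rational functions, we interpolate in the derivatives of $u$ and $v$ separately and then eliminate $v$.

*Proof.* Set
$$\theta=\kappa/10,\quad c=\theta/10,\quad s=\lfloor n^{1/5}\rfloor,\quad m=s^3,$$
$$H_s=\sum_{j\le s}\frac1j,\qquad \Omega=\frac{2(1+\theta)sm}{H_s},\qquad D=D_1+D_2+2s.$$

**Step 1: the unknowns.** We seek a polynomial $Q(X,U_0,\dots,U_s,V_0,\dots,V_s)$. A *tail* is a monomial in the $U_j,V_j$ with $j\ge1$. Give $U_j$ and $V_j$ *weight* $j$. Give each $U_j$ *cost* $D_1+s$ and each $V_j$ cost $D_2+s$. We allow in $Q$ the monomials $X^tU_0^bV_0^{b'}\pi$ with $t<\theta mn$ and $b,b'<\theta m$, where $\pi$ is a tail of weight at most $\Omega$ and cost at most $(1+\theta)^2mD$.

Let $\mathrm{vol}(\Omega)$ be the volume of the simplex of nonnegative real exponent vectors in $\mathbb R^{2s}$ of weight at most $\Omega$. A coordinate of weight $j$ has mean $\Omega/((2s+1)j)$ on this simplex. So the mean cost is $DH_s\Omega/(2s+1)\le(1+\theta)mD$.

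By Markov's inequality, at least a $\theta/2$ fraction of the simplex obeys the cost bound. Rounding exponents down preserves both bounds, and each lattice point receives volume at most 1. Hence there are at least $\frac12\theta^4m^3n\,\mathrm{vol}(\Omega)$ allowed monomials.

**Step 2: the conditions.** For each $i$ and each $y\in\mathcal Y_i$, substitute
$$X=a_i+T,\qquad U_0=E+yV_0-\sum_{j=1}^s(-T)^j(U_j-yV_j),$$
where $T,E$ are new variables. Require that every monomial with $T$-degree less than $m$ and $E$-degree less than $s^2$ has coefficient zero.

Any such monomial that can occur has $V_0$-degree less than $m$. Its tail has weight at most $\Omega+m$, because each new variable of weight $j$ comes with $T^j$. Attaching unit cubes to lattice points shows that the number of these tails is at most
$$\mathrm{vol}\big(\Omega+m+s(s+1)\big)\le \exp\!\Big(\frac{2s(m+s(s+1))}{\Omega}\Big)\mathrm{vol}(\Omega)\le \exp(3)\,s^{1/(1+\theta)}\,\mathrm{vol}(\Omega).$$
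So there are at most $\exp(3)\,n^{1+c}m^3s^{-\theta/(1+\theta)}\mathrm{vol}(\Omega)$ linear conditions. For large $n$ this is less than the number of unknowns, so a nonzero $Q$ exists. Its degree in the $U$ and $V$ variables is at most $\Omega+m\le B:=4s^4<p$.

**Step 3: a differential equation.** Let $\mathbb L=\mathbb F(X)$, and identify $\mathcal A=\mathbb L[Z]/(Z^{s+1})$ with $\mathbb L^{s+1}$. The map
$$J(g)=g(X+Z)=\sum_jg^{[j]}Z^j \bmod Z^{s+1}$$
is a ring homomorphism $\mathbb L\to\mathcal A$, and $j!\,g^{[j]}=g^{(j)}$.

Suppose that $u,v$ are polynomials over any extension of $\mathbb F$, and that $w=u-yv$ vanishes at $a_i$. Put $(U,V)=(J(u),J(v))$. Then $E=\sum_{j\le s}(-T)^jw^{[j]}(X)$. This is divisible by $T^{s+1}$, since the full Taylor sum equals $w(X-T)=w(a_i)=0$. By Step 2, $(X-a_i)^m$ divides $Q(X,J(u),J(v))$.

Now let $\rho=u/v$, in lowest terms, be one of the functions being counted. Let $g=\sum_{j\le s}z_jX^j$ have indeterminate coefficients. The polynomial $Q(X,J(gu),J(gv))$ has at least $(1-\kappa)n$ zeros of multiplicity $m$. Its degree is at most
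$$\theta mn+\theta mD+(1+\theta)^2mD\le(1-2\kappa+6\theta)mn<(1-\kappa)mn.$$
So it vanishes identically in $X$ and the $z_j$.

Specialize the $z_j$ to arbitrary elements of $\mathbb L$. Then $\sum_j z_j(X+Z)^j$ takes every value in $\mathcal A$. Since $J(v)$ is a unit, we get $Q(X,GJ(\rho),G)=0$ for all $G\in\mathcal A$. As $\mathbb L$ is infinite, we can fix a unit $G$ for which $Q(X,\cdot,G)$ is a nonzero polynomial. Multiplication by $G$ is an invertible linear map. We thus obtain one nonzero $Q_0\in\mathbb L[Y_0,\dots,Y_s]$, of degree at most $B$, such that every counted $\rho$ satisfies
$$Q_0(\rho,\rho',\dots,\rho^{(s)})=0.$$

**Step 4: counting solutions.** Obtain $Q_{t+1}$ from $Q_t$ by differentiating in the highest variable that occurs. Since $B<p$, this reaches a nonzero element of $\mathbb L$ within $B$ steps. So each $\rho$ solves some $Q_t$ but not $Q_{t+1}$. Fix $t$ and the exact degree $D'$ of the reduced denominator of $\rho$. There are at most $n^2$ choices.

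Let $Y_j$ be the highest variable of $Q_t$. Put $S=Q_{t+1}$ and $z=(\rho,\dots,\rho^{(j)})$. Define derivations
$$\mathcal D_0=\partial_X+\sum_{l<j}Y_{l+1}\partial_{Y_l},\qquad \mathcal D=S\,\mathcal D_0-(\mathcal D_0Q_t)\,\partial_{Y_j}.$$
Differentiating $Q_t(z)=0$ shows that $(R(z))'=(\mathcal DR)(z)/S(z)$ for every $R\in\mathbb L[Y_0,\dots,Y_j]$. Hence $\rho^{(l)}=N_l(z)/S(z)^{2l}$, where
$$N_0=Y_0,\qquad N_{l+1}=S\,\mathcal DN_l-2lN_l\,\mathcal DS,\qquad \deg N_l\le1+2lB.$$

For $y\in\mathcal Y_i$, consider the following square linear system in $U,V\in\mathbb L[T]$ of degrees at most $D_1$ and $D'$:
$$U\equiv V\rho(X+T)\pmod{T^{D_1+D'+1}},\qquad U(a_i-X)=yV(a_i-X).$$
The congruence forces $Uv(X+T)=Vu(X+T)$. So its solutions are exactly the scalar multiples of $(u(X+T),v(X+T))$. The determinant therefore vanishes exactly when $\rho(a_i)=y$.

The entries depend on $\rho$ only through $\rho^{(l)}/l!$ with $l<n$. After we multiply each entry by $S(z)^{2n}$, the determinant is a polynomial in $z$ of degree at most $n^4$, whose coefficients do not depend on $\rho$. The zero pattern of these at most $n^2$ polynomials determines more than $D_1+D_2$ values of $\rho$, and hence determines $\rho$. The total count is at most $n^2(n^6+1)^{s+1}\le\exp(n^{1/3})$. ∎

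## 4. Biased polynomial phases

Fix $d<p$. For $P=(P_1,\dots,P_n)\in\mathcal P_d^n$, write $P_i(x)=\sum_m\lambda_{m,i}x^m$ and $\lambda_m(g)=\sum_i\lambda_{m,i}g(a_i)$. Put
$$\Phi_P(\varphi)=\sum_iP_i(\varphi_i)=\sum_{m=1}^d\lambda_m(\varphi^m).$$

Call $P$ **$r$-major** if there is a nonzero polynomial $v$ of degree at most $r$ such that, for each $1\le m\le d$,
$$\lambda_m(g)=0\quad\text{whenever } v\mid g\text{ and }\deg g\le m(k-1)-r. \tag{1}$$
Given $r$, we fix one such $v$ for each major tuple, taking $v=1$ for the zero tuple. Put $E_P=\{i:v(a_i)=0\}$, so that $|E_P|\le r$. By the binomial theorem, (1) makes $\lambda_m(\varphi^m)$ constant on the cosets of
$$\mathcal V=\{g: v\mid g,\ \deg g\le k-1-r\}. \tag{2}$$

The next lemma is a form of Weyl's inequality over $\mathbb F[X]$.

**Lemma 7.** There is $C_d\ge1$ with the following property. If $s\ge1$ is an integer, $k>C_ds$, and $|\mathbb E\,e(\Phi_P(\varphi))|\ge p^{-s}$, then $P$ is $C_ds$-major.

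*Proof.* We first prove a claim. Let $\lambda$ be a linear functional on $\mathbb F[X]$, let $1\le m\le d$ and $t\ge1$, and let $k'>2r'$ where $r'=mt$. Suppose that, with probability at least $p^{-t}$ over $h_1,\dots,h_{m-1}$ of degree less than $k'$,
$$\lambda(h_1\cdots h_{m-1}g)=0\quad\text{for all }g\text{ with }\deg g<k'. \tag{3}$$
The claim is that some $v_0\ne0$ of degree at most $r'$ has $\lambda(v_0g)=0$ whenever $\deg g\le m(k'-1)-2r'$.

For $m=1$ take $v_0=1$. Otherwise, (3) defines a subspace in each $h_j$ separately. So restricting the $h_j$ to subspaces, one at a time, cannot lower its probability. Restrict $h_j$ to $X^{b_j}\mathbb F[X]_{\le t}$, where $0\le b_j\le k'-1-t$. Some $h_j$ is zero with probability at most $(m-1)p^{-t-1}<p^{-t}$. Hence for each $0\le b\le(m-1)(k'-1-t)$ there is $v_b\neq0$, of degree at most $r'$, with
$$\lambda(X^bv_bg)=0\quad\text{for all }g\text{ with }\deg g<k'.$$

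If the claim fails for $v_0$, then the least $l$ with $\lambda(v_0X^l)\ne0$ satisfies $k'\le l\le m(k'-1)-2r'$. Take
$$b=l-(k'-1-r'),\qquad g=v_0X^{k'-1-r'-\deg v_b}.$$
Both are in the allowed ranges. But $X^bv_bg$ is $v_0$ times a polynomial of degree exactly $l$, so $\lambda$ does not vanish on it. This contradiction proves the claim.

We now establish (1) for $m=d,\dots,1$ in turn, starting from $v=1$ and $r=0$. Suppose it holds in all degrees above $m$. Put $k'=k-r-\deg v$, so that $\mathcal V=v\,\mathbb F[X]_{<k'}$. On some coset $\varphi_*+\mathcal V$, the average of $e(\Phi_P)$ has modulus at least $p^{-s}$.

The function $g\mapsto\Phi_P(\varphi_*+vg)$ has degree at most $m$, and its degree-$m$ part is $\lambda_m(v^mg^m)$. Applying Cauchy–Schwarz $m-1$ times (Weyl differencing) gives the hypothesis of the claim, with $\lambda=\lambda_m(v^m\,\cdot)$ and $t=2^{m-1}s$. Replace $v$ by $v^mv_0$ and $r$ by $2mr+2r'$. Then (1) holds in all degrees at least $m$.

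The final $r$ is at most $C_ds$ for a suitable $C_d$. The assumption $k>C_ds$ ensures $k'>2r'$ at each stage. ∎

Put $w_i=\prod_{l\ne i}(a_i-a_l)^{-1}$ and
$$\mathcal R_m(r)=\{u/v:\ v\neq 0,\ \deg v\le r,\ \deg u\le n-m(k-1)+2r\},$$
where $u=0$ is always allowed. These sets are closed under scalar multiplication, and $\mathcal R_m(r)+\mathcal R_m(r')\subseteq\mathcal R_m(r+r')$.

**Lemma 8.** Fix $\alpha\in(0,1]$. There is $c_0>0$ such that the following hold for large $n$, $k\ge\alpha n$, $r\le\alpha n/8$ and $m\ge1$.

1. Each $r$-major $P$ has a *symbol* $(\rho_1,\dots,\rho_d)$, with $\rho_m\in\mathcal R_m(r)$ and $\lambda_{m,i}=w_i\rho_m(a_i)$ for $i\notin E_P$.
2. Distinct members of $\mathcal R_m(r)$ agree at no more than $(1-\alpha/2)n$ points.
3. If $|\mathcal Y_i|\le n^{c_0}$ for all $i$, then at most $\exp(n^{1/3})$ members of $\mathcal R_m(r)$ have $w_i\rho(a_i)\in\mathcal Y_i$ for all but at most $\alpha n/4$ indices.

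*Proof.* Let $u_m$ be the polynomial of degree less than $n$ with $w_iu_m(a_i)=\lambda_{m,i}v(a_i)$, and set $\rho_m=u_m/v$. For $\deg G<n$, the sum $\sum_i w_iG(a_i)$ is the coefficient of $X^{n-1}$ in $G$. So if $u_m\ne0$, then $\lambda_m(vX^{n-1-\deg u_m})\ne0$. By (1), $\deg u_m\le n-m(k-1)+2r$. This proves part 1.

The numerator and denominator degree bounds sum to at most $\max(r,\,n-k+1+3r)\le(1-\alpha/2)n$. This gives part 2, and Proposition 6 with $\kappa=\alpha/4$ gives part 3. ∎

## 5. The induction, and its first half

Put $\alpha_d=2/(d+1)$. The following two statements concern all codes with $k\ge\alpha_dn$.

**Inv($d$).** For every $\delta>0$ there is $\beta>0$ such that, for every $\varepsilon>0$, there is $\gamma>0$ for which the following holds for large $n$. If $\|f_i\|_2\le1$ and $\|f_i\|_\infty\le n^\beta$ for all $i$, and $\|f_i\|_{(d)}\le n^{-\varepsilon}$ for at least $\delta n$ indices, then $|\Lambda(f)|\le n^{-\gamma n}$.

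**Exp($d$).** For every $\tau\in(0,\alpha_d/20]$ there is $c>0$ for which the following holds for large $n$. If $|f_i|\le1$ for all $i$, then there is a family $\mathcal F$ of at most $\exp(\sqrt n)$ tuples in $\mathcal P_d^n$ such that
$$\Big|\Lambda(f)-\prod_i\mathbb Ef_i\Big|\le n^{-cn}+\sum_{P\in\mathcal F}\ \prod_{i\in E_P}\|f_i\|_1\prod_{i\notin E_P}|\hat f_i(P_i)|. \tag{4}$$
Each $P\in\mathcal F$ is $\tau n$-major and has $P_i\ne0$ for at least $\alpha_dn/4$ indices outside $E_P$.

Inv(1) is immediate, because $k\ge n$ makes all the $\varphi_i$ independent. We prove
$$\text{Inv}(d)\Rightarrow\text{Exp}(d)\Rightarrow\text{Inv}(d+1).$$

**Proposition 9.** Inv($d$) implies Exp($d$).

*Proof.* Write $\alpha=\alpha_d$, $r=\tau n$ and $\delta=\tau/(4C_d)$. Here "major" means $r$-major. Take $\beta$ from Inv($d$), set $\varepsilon=\min(\beta/3,\delta/3,c_0/3,1/7)$, and take the corresponding $\gamma$.

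**Decomposition.** Let $S_i$ consist of $0$ and all $P\in\mathcal P_d$ with $|\hat f_i(P)|\ge n^{-\varepsilon}$. Put
$$f_{i,P}=\hat f_i(P)e(P),\qquad g_i=\sum_{P\in S_i}f_{i,P},\qquad f_{i,*}=f_i-g_i.$$
Lemma 5 and Weil's bound give
$$|S_i|\le3n^{2\varepsilon},\quad \|g_i\|_2\le2,\quad \|f_{i,*}\|_2\le3,\quad \|f_{i,*}\|_{(d)}\le n^{-\varepsilon}+d|S_i|/\sqrt p\le2n^{-\varepsilon}.$$

Expand $\Lambda(f)$ as the sum of $\Lambda(f_{1,\omega_1},\dots,f_{n,\omega_n})$ over the *words* $\omega\in\prod_i(S_i\cup\{*\})$. Call a word *heavy* if it has at least $\delta n$ stars, and *light* otherwise.

**Centres.** Call a major tuple *relevant* if $P_i\in S_i$ for all but at most $\delta n$ indices. Since $\delta n+r\le\alpha n/4$, Lemma 8(3) shows that relevant tuples have at most $\exp(dn^{1/3})\le\exp(\sqrt n)$ different symbols. For each of these symbols choose one relevant tuple, called a *centre*. For the zero symbol choose the zero tuple. Let $\mathcal F$ be the set of nonzero centres.

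Major tuples with the same symbol differ in at most $2r$ places. By Lemma 8(2), major tuples $P,P'$ with different symbols differ in at least $\alpha n/2-2r\ge\max(8r,\alpha n/4)$ places outside $E_P\cup E_{P'}$. So $\mathcal F$ has the required properties. Moreover, the *balls* of words within Hamming distance $3r$ of the centres are disjoint.

**The sum over one ball.** Fix a centre $P$. Put $E=E_P$, $F_i=f_ie(-P_i)$ and $M=\{i:P_i\notin S_i\}$. Let $b_i=\hat f_i(P_i)$ for $i\notin M$, and $b_i=0$ for $i\in M$. The words that differ from $P$ exactly on a set $D$ contribute
$$\prod_{i\notin D}b_i\cdot\mathbb E\Big[e(\Phi_P(\varphi))\prod_{i\in D}(F_i(\varphi_i)-b_i)\Big].$$

Let $|D|\le3r$, which is at most $\dim\mathcal V$. On a coset of the space $\mathcal V$ in (2), the phase $\Phi_P$ and the values $\varphi_i$ for $i\in E$ are constant. The values $\varphi_i$ for $i\in D\setminus E$ are independent and uniform. So each $i\in D\setminus E$ gives a factor $\hat f_i(P_i)-b_i$, and the contribution vanishes unless $D\setminus E=M\setminus E$.

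Every $D$ with $D\setminus E=M\setminus E$ has size at most $3r$. Summing over these sets, the ball contributes exactly
$$\prod_{i\notin E}\hat f_i(P_i)\cdot\mathbb E\Big[e(\Phi_P(\varphi))\prod_{i\in E}F_i(\varphi_i)\Big].$$
For $P=0$ this is $\prod_i\mathbb Ef_i$. For the other centres it is bounded by the corresponding term of (4), because $|E|\le k$.

Now $\Lambda(f)$ is the sum over the balls, plus the sum over all heavy words, minus the sum over heavy words in the balls, plus the sum over light words outside the balls. We bound the last three sums.

**Heavy words.** Group all heavy words by their set of stars. Group the heavy words in a given ball by their set of stars and their set of agreements with the centre. In either case there are at most $3^n$ groups.

Each group sums to one value of $\Lambda$, whose arguments are among $f_{i,*}$, $g_i$, $b_ie(P_i)$ and $g_i-b_ie(P_i)$. These functions have $L^2$ norm at most 3 and supremum at most $n^\beta$. Divide them by 3 and apply Inv($d$). Together the two heavy sums are at most $(1+\exp\sqrt n)\,9^nn^{-\gamma n}$ in modulus.

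**Light words outside the balls.** Expand each starred function in its ordinary Fourier series. Its coefficients have $\ell^1$ norm at most $3\sqrt p\le p$. This replaces the stars by members of $\mathcal P_1$.

No resulting tuple is major. If one were, it would be relevant, hence within $2r$ of a centre, and the word would lie in a ball. Apply Lemma 7 with $s=\lfloor r/C_d\rfloor\ge3\delta n$. Each such word contributes at most $p^{\delta n-s}\le n^{-2\delta n}$. There are at most $(4n^{2\varepsilon})^n\le n^{\delta n}$ words.

Thus (4) holds with $c=\min(\gamma,\delta)/2$. ∎

## 6. A rigidity lemma

In Sections 6 and 7 we consider sequences of instances with $n\to\infty$, and conclusions are for large $n$. The letter $K$ denotes a quantity with $2\le K=n^{o(1)}$.

Fix $\alpha\in(0,1]$ and $0<\delta\le\alpha/8$, and assume $k\ge\alpha n$. Let $Z$ be a polynomial that vanishes at none of $a_1,\dots,a_n$. For an integer $k_1$ with $\delta n\le k_1\le n/2$, put
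$$\mathcal H=\{Zg:\deg g<k_1\}.$$
Write $h_i=h(a_i)$. Any $k_1$ of the $h_i$ determine $h$, and they are independent and uniform for random $h\in\mathcal H$. We will use the following observation several times.

**Rare sets.** Suppose $H\subseteq\mathcal H$ has density at least $K^{-n}$, and sets $B_i\subseteq\mathbb F$ have density at most $(4K)^{-1/\delta}$. Then at least half of the $h\in H$ have $h_i\in B_i$ for fewer than $\delta n$ indices. Indeed, by a union bound the exceptions have density at most $2^n(4K)^{-n}\le K^{-n}/2$ in $\mathcal H$.

A *graph* is a subset of $\mathbb F^2$ whose points have distinct first coordinates.

**Lemma 10.** Let $H\subseteq\mathcal H$ have density at least $K^{-n}$. Let $J\subseteq[n]$ have size at least $(1-\alpha/8)n$, and let $r\le\alpha n/16$ and $m\ge1$. For $i\in J$, let $\Gamma_i$ be a graph with $|\Gamma_i|\ge p/K$ and $|\Gamma_i-\Gamma_i|\le Kp$. Suppose that for each $h\in H$ there is $\rho_h\in\mathcal R_m(r)$ with
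$$(h_i,\ w_i\rho_h(a_i))\in\Gamma_i\qquad\text{for all }i\in J.$$
Then for all but at most $2\delta n$ indices $i\in J$, some line contains at least $p/(4K^{6/\delta})$ points of $\Gamma_i$.

As in the sum-product argument of [BKT], we track the dilates of $\Gamma_i$ that are additively close to it. Passing from $t$ to $t+1$ normally loses a polynomial factor. Here list recovery removes that loss, so the step can be repeated through the whole prime field.

*Proof.* Put $L=K^{6/\delta}$. For $t\in\mathbb F^*$, let $t\cdot\Gamma$ denote the dilate, and put
$$\mathcal E_i(t)=p^{-3}\,\#\{(x_1,\dots,x_4)\in\Gamma_i^4:\ x_1-x_2=t(x_3-x_4)\}\le1.$$
Call $t$ *good* if $\mathcal E_i(t)<1/L$ for fewer than $\delta n$ indices $i\in J$. By Cauchy–Schwarz, $\mathcal E_i(1)\ge K^{-5}$, so $1$ is good. We show that if $t$ is good and $t+1\ne0$, then $t+1$ is good.

Suppose $\mathcal E_i(t)\ge1/L$, and write $\Gamma=\Gamma_i$. For some $x_2,x_4$, the set $B=(\Gamma-x_2)\cap t\cdot(\Gamma-x_4)$ has size at least $p/L$. Since $|\Gamma-\Gamma|\le K^2|\Gamma|$, the Ruzsa and Plünnecke–Ruzsa inequalities give
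$$|\Gamma+\Gamma+\Gamma+t\cdot\Gamma|\le\frac{|\Gamma+\Gamma+\Gamma-B|\;|B+t\cdot\Gamma|}{|B|}\le K^{12}Lp.$$

Let $Y$ be the intersection of $\Gamma+(t+1)\cdot\Gamma$ with a vertical line. Then $Y+\Gamma\subseteq\Gamma+\Gamma+\Gamma+t\cdot\Gamma$. Also $|Y+\Gamma|=|Y||\Gamma|$, because $\Gamma$ is a graph. Hence $|Y|\le K^{13}L=n^{o(1)}$.

Let $W=\{(h,\rho_h):h\in H\}$. Every $(h,\rho)\in W+(t+1)\cdot W$ has $\rho\in\mathcal R_m(2r)$. Once $h$ is fixed, the value $w_i\rho(a_i)$ lies in a fixed set of size $n^{o(1)}$ for all but at most $(\alpha/8+\delta)n\le\alpha n/4$ indices. By Lemma 8(3),
$$|W+(t+1)\cdot W|\le\exp(n^{1/3})\,p^{k_1}\le K^np^{k_1}.$$

By Cauchy–Schwarz, the equation $x_1-x_2=(t+1)(x_3-x_4)$ has at least $K^{-5n}p^{3k_1}$ solutions in $W$. For any $I\subseteq J$ of size $k_1$, the linear map $(h,\rho)\mapsto(h_i,w_i\rho(a_i))_{i\in I}$ sends $W$ injectively into $\prod_{i\in I}\Gamma_i$. Therefore
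$$\prod_{i\in I}\mathcal E_i(t+1)\ge K^{-5n}.$$
If $t+1$ were not good, some choice of $I$ would make this product at most $L^{-\delta n}=K^{-6n}$. So $t+1$ is good.

Since $p$ is prime, every $t\in\mathbb F^*$ is good. Hence all but at most $2\delta n$ indices have $\mathcal E_i(t)\ge1/L$ for at least half of the $t$. Fix such an $i$, and let $\ell$ be the largest number of collinear points of $\Gamma_i$.

Count the solutions $(t,x_1,\dots,x_4)$ of $x_1-x_2=t(x_3-x_4)$. At most $p^3$ have $x_3=x_4$. At most $p^3\ell$ have $x_3\ne x_4$, since $x_2,x_3,x_4$ then confine $x_1$ to a line, and $x_1$ determines $t$. So $(p-1)/(2L)\le1+\ell$, which gives $\ell\ge p/(4L)$. ∎

## 7. The second half of the induction

**Proposition 11.** Exp($d$) implies Inv($d+1$).

*Proof.* Write $N$ for the length and $\delta_0$ for the parameter $\delta$ in Inv($d+1$). We may assume $\delta_0\le1/4$. Put $\alpha=\alpha_d$, and choose $\tau>0$ with
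$$2\cdot4^d\tau\le\min(\alpha/16,\ \delta_0/2).$$
Put $\delta=\tau/2$. Take $c$ from Exp($d$) for this $\tau$, and set $\beta=\min(c/4,1/8)$.

Suppose Inv($d+1$) fails with this $\beta$ for some $\varepsilon>0$. Then there is a sequence of instances with $N\to\infty$ that satisfy its hypotheses and have $|\Lambda(f)|\ge N^{-o(N)}$. Call an index $i$ *uniform* if $\|f_i\|_{(d+1)}\le N^{-\varepsilon}$.

### Shortening the code

Choose a set $T$ of $\lceil N/(d+2)\rceil$ indices whose complement contains at least $\delta_0N$ uniform indices. Relabel the complement as $[n]$. Then $n\ge N/2$ and $k\ge\alpha n$. From now on, $w_i$ and $\mathcal R_m$ refer to these $n$ points.

Let $Z=\prod_{i\in T}(X-a_i)$ and $k_1=\lfloor\tau n\rfloor$, and define $\mathcal H$ as in Section 6. Since $|T|+k_1\le k$, adding $h\in\mathcal H$ to $\varphi$ preserves its distribution and its values on $T$. Average over $h$ and apply Cauchy–Schwarz, using $\mathbb E\prod_{i\in T}|f_i(\varphi_i)|^2\le1$. This gives
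$$|\Lambda(f)|^2\le\mathbb E_{h\in\mathcal H}\,\mathbb E_\varphi\prod_{i=1}^nf_i^h(\varphi_i),\qquad f_i^h(x)=f_i(x+h_i)\overline{f_i(x)}.$$

We have $\|f_i^h\|_1\le1$ and $\|f_i^h\|_\infty\le n^{3\beta}$. Apply Exp($d$) to the functions $n^{-3\beta}f_i^h$ and rescale. The inner average has modulus at most
$$n^{-\beta n}+(1+\exp\sqrt n)\max_{P}\prod_{i\notin E_P}\big|\widehat{f_i^h}(P_i)\big|,$$
where $P$ ranges over the $\tau n$-major tuples.

All factors in the product are at most 1. So the maximum is at least $n^{-o(n)}$ for a set of $h$ of density $n^{-o(n)}$. For each such $h$, all but $\tau n$ of the factors are at least $n^{-o(1)}$, uniformly in $h$. At a cost of $2^{-n}$ in density, we may assume that the set of exceptional indices, including $E_P$, is the same for all $h$.

Put $r_j=2\cdot4^{d-j}\tau n$. By Lemma 8(1), we have proved the case $j=d$ of the following statement, with $F_i=G_i=f_i$.

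**S($j$).** There exist

* $K=n^{o(1)}$ and a set $H\subseteq\mathcal H$ of density at least $K^{-n}$;
* a set $J\subseteq[n]$ of size at least $n-r_j$;
* for $i\in J$, functions $F_i,G_i$, each of the form $f_i\,e(Q)$ for some $Q\in\mathcal P_{d+1}$;
* functions $\rho_{h,m}\in\mathcal R_m(r_j)$, for $h\in H$ and $1\le m\le j$,

such that, with $P_{h,i}(x)=w_i\sum_{m=1}^j\rho_{h,m}(a_i)x^m$,
$$\big|\mathbb E_xF_i(x+h_i)\overline{G_i(x)}\,e(-P_{h,i}(x))\big|\ge1/K\qquad(h\in H,\ i\in J). \tag{5}$$

### S($j$) implies S($j-1$), for $j\ge1$

We shrink $H$ and $J$ and replace $K$ by $K^{O(1)}$ a bounded number of times. Throughout, $K_1=(4K)^{1/\delta}$ for the current value of $K$.

**(a) The leading coefficients lie on graphs with small difference sets.** This step is Gowers's additive-quadruple argument [G]. Let $\Omega_i$ be the set of pairs $(t,P)\in\mathbb F\times\mathcal P_j$ with
$$|\mathbb E_xF_i(x+t)\overline{G_i(x)}e(-P(x))|\ge1/K.$$
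The quantities $\|F_i(\cdot+t)\overline{G_i}\|_2^2$ are at most $N^{2\beta}\le p^{1/4}$, and their sum over $t$ is at most $p$. Lemma 5 gives $|\Omega_i|\le2K^2p$.

Consider a subset $\{(t,P_t):t\in A\}$ of $\Omega_i$ with $|A|\ge p/K_1$. Let $\psi(t)$ be the coefficient of $x^j$ in $P_t$. For suitable unimodular numbers $\zeta_t$, the kernel
$$M(x,z)=1_A(z-x)\,\zeta_{z-x}\,e(-P_{z-x}(x))$$
satisfies $\mathbb E_{x,z}M(x,z)F_i(z)\overline{G_i(x)}\ge(KK_1)^{-1}$. Two applications of Cauchy–Schwarz give
$$\mathbb E\,M(x,z)\overline{M(x',z)}\;\overline{M(x,z')}M(x',z')\ge(KK_1)^{-4}.$$

Put $(t_1,t_2,t_3,t_4)=(z-x,\,z-x',\,z'-x,\,z'-x')$, so that $t_1-t_2=t_3-t_4$. For fixed $t_1,\dots,t_4$, the phase is a polynomial in $x$. Its coefficient of $x^j$ is $-\psi(t_1)+\psi(t_2)+\psi(t_3)-\psi(t_4)$. Unless this vanishes, the average over $x$ has modulus at most $d/\sqrt p$.

So the graph of $\psi$ contains at least $K^{-O(1)}p^3$ additive quadruples. By Balog–Szemerédi–Gowers, it has a subgraph of size at least $K^{-O(1)}p$ whose difference set has size at most $K^{O(1)}p$.

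Remove the corresponding piece from $\Omega_i$, and repeat until the remainder has fewer than $p/K_1$ distinct first coordinates. This produces at most $K^{O(1)}$ pieces. By the rare-sets observation, for at least half of the $h\in H$, the pair $(h_i,P_{h,i})$ lies in the remainder for fewer than $\delta n$ indices.

Pigeonhole on which piece, or the remainder, contains each of these pairs. Delete the remainder indices from $J$, and enlarge $K$. We obtain graphs $\Gamma_i$ satisfying the hypotheses of Lemma 10, with $\rho_h=\rho_{h,j}$.

**(b) The graphs can be taken to be lines.** Put $L_1=4K_1^{6/\delta}$. Remove collinear subsets of size at least $p/L_1$ from $\Gamma_i$ for as long as possible. At most $L_1$ subsets are removed. Let $\Gamma_i'$ be what is left, and call it *small* if $|\Gamma_i'|<p/K_1$.

Use the rare-sets observation, and then pigeonhole over subsets of $J$. This shrinks $H$ to a set of density at least $(4K)^{-n}\ge K_1^{-n}$ on which
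$$J'=\{i\in J:(h_i,w_i\rho_{h,j}(a_i))\in\Gamma_i'\}$$
does not depend on $h$ and contains fewer than $\delta n$ indices with $\Gamma'_i$ small.

Apply Lemma 10 with $K_1$ in place of $K$. Use the graph $\Gamma_i'$ when $i\in J'$ and $\Gamma_i'$ is not small, and use $\Gamma_i$ otherwise. No $\Gamma_i'$ has $p/L_1$ collinear points, so $|J'|\le3\delta n$.

Delete $J'$ from $J$, pigeonhole on the collinear subsets, and enlarge $K$. Each of these subsets is a graph with more than one point, so its line is not vertical. Hence there are $\sigma_i,\nu_i\in\mathbb F$ with
$$w_i\rho_{h,j}(a_i)=\sigma_ih_i+\nu_i\qquad(h\in H,\ i\in J). \tag{6}$$

**(c) Removing the leading coefficient.** Since $|H|\ge K^{-n}p^{k_1}\ge2$, we can pick distinct $h'=Zg'$ and $h''=Zg''$ in $H$. Put
$$\xi=\frac{\rho_{h',j}-\rho_{h'',j}}{g'-g''}.$$
Delete from $J$ the fewer than $k_1$ indices at which $g'-g''$ vanishes. By (6), $\sigma_iZ(a_i)=w_i\xi(a_i)$ for all remaining $i$.

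Multiply $F_i$ by $e\big(-\sigma_ix^{j+1}/(j+1)\big)$, and multiply $G_i$ by $e\big(-\sigma_ix^{j+1}/(j+1)+\nu_ix^j\big)$. Then (5) holds with $P_{h,i}$ replaced by
$$P_{h,i}(x)-\frac{\sigma_i}{j+1}\big((x+h_i)^{j+1}-x^{j+1}-h_i^{j+1}\big)-\nu_ix^j.$$
By (6), the coefficient of $x^j$ is now zero. For $h=Zg$ and $1\le m<j$, the coefficient of $x^m$ is $w_i\tilde\rho_{h,m}(a_i)$, where
$$\tilde\rho_{h,m}=\rho_{h,m}-\frac1{j+1}\binom{j+1}{m}\,\xi\,g\,h^{j-m}.$$

We have $k_1\le r_j$ and $\deg h\le k-1$. So $\xi gh^{j-m}$ has a denominator of degree at most $3r_j$ and a numerator of degree at most $n-m(k-1)+5r_j$. It therefore lies in $\mathcal R_m(3r_j)$, and $\tilde\rho_{h,m}\in\mathcal R_m(4r_j)=\mathcal R_m(r_{j-1})$.

Steps (a)–(c) deleted at most $4\delta n+k_1\le3r_j$ indices. This proves S($j-1$).

### S(0) is impossible

Since $r_0\le\delta_0n/2$, the set $J$ contains at least $\delta n$ uniform indices. For each of them, every ordinary Fourier coefficient of $F_i$ has modulus at most $n^{-\varepsilon}$. By Parseval's identity,
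$$\mathbb E_t\big|\mathbb E_xF_i(x+t)\overline{G_i(x)}\big|^2=\sum_{P\in\mathcal P_1}|\hat F_i(P)|^2|\hat G_i(P)|^2\le n^{-2\varepsilon}.$$
So (5) confines $h_i$ to a set of density at most $K^2n^{-2\varepsilon}\le(4K)^{-1/\delta}$. This holds for every $h\in H$ at each of at least $\delta n$ indices, which contradicts the rare-sets observation. ∎

By Propositions 9 and 11, Exp($d$) holds for every $d$.

## 8. Proofs of the main results

**Proof of Theorem 1.** Choose $d$ with $\alpha_d\le\alpha$. Apply Exp($d$), with $\tau=\alpha_d/20$, to $f_i=1_{A_i}$, and call its constant $c_1$. We will take $c\le\min(c_1/2,1/5)$.

Let $0\ne P\in\mathcal P_d$. For some real $\vartheta$,
$$|\hat f_i(P)|=\frac1p\sum_{x\in A_i}\cos2\pi\big(P(x)/p-\vartheta\big).$$
The map $P$ is at most $d$-to-one. So $P(x)/p$ is within $\mu/(8d)$ of $\vartheta$ modulo 1 for at most $\mu p/4+d\le|A_i|/2$ values of $x$. Since $\cos2\pi y\le1-8y^2$ for $|y|\le1/2$, we get
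$$|\hat f_i(P)|\le\mu_i\big(1-\mu^2/(16d^2)\big).$$

Also $\hat f_i(0)=\|f_i\|_1=\mu_i$. Dividing (4) by $\prod_i\mu_i$ bounds the relative error by
$$n^{-c_1n/2}+\exp\Big(\sqrt n-\frac{\alpha_d\,\mu^2n}{64d^2}\Big).$$
As $\mu^2n\ge n^{3/5}$, this is at most $\exp(-c\mu^2n)$ for small enough $c$ and large $n$. ∎

**Proof of Theorem 2.** Fix the random coins. The inputs that produce a given transcript form a box $A_1\times\dots\times A_n$, so the protocol partitions $\mathbb F^n$ into at most $2^{mn}$ boxes. Put $\mu=2^{-8m/\alpha}$, and call a side *thin* if its density is less than $\mu$.

Given the secret, any $k-1$ shares are independent and uniform. A box with at least $\alpha n/4$ thin sides therefore has probability at most $\mu^{\alpha n/4}=2^{-2mn}$. For every secret, all such boxes together have probability at most $2^{-mn}$.

Take any other box, and let $S$ be its set of thin sides. Condition on the secret and on the shares in $S$. Then $\varphi=\varphi_*+Zg$, where $\varphi_*$ is fixed, $Z$ vanishes exactly at the conditioned points, and $g$ is uniform of degree less than $k-1-|S|$. This number is at least $\alpha n/2$. The remaining constraints require the values $g(a_i)$ to lie in affine images of the $A_i$.

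If $c$ is small enough, Theorem 1 applies to these constraints at rate $\alpha/2$. So for every secret, the box has probability $(1\pm\eta)\prod_i|A_i|/p$, where $\eta=\exp(-\Omega_\alpha(\mu^2n))$. The statistical distance is at most $\eta+2^{-mn}$. Choosing $C$ large and then $c$ small gives both stated bounds. ∎

**Proof of Corollary 3.** By Theorem 2, a transcript of at most $cn\log_2n$ bits allows a uniform secret to be guessed with probability at most $1/p+\exp(-\sqrt n)<1/2$. Downloading $k$ symbols costs $k\lceil\log_2p\rceil$ bits, which is $O(n\log n)$ when $p\le n^{O(1)}$. ∎

**Proof of Proposition 4.** Let $M=\lfloor N/100\rfloor$. By the standard expansion property of random bipartite graphs (see [SS]), there are $\alpha_0>0$ and five-element sets $T_1,\dots,T_N\subseteq[M]$ such that any $s$ of them, with $1\le s\le\alpha_0N$, cover more than $5s/2$ elements. Some element is then covered exactly once. Hence any $k=\lfloor\alpha_0N\rfloor$ of the linear forms $y_i=\sum_{j\in T_i}x_j$ are independent.

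Substitute $x=Gz$, where $G$ is an $M\times k$ matrix. The product of the determinants of all sets of $k$ resulting forms is a nonzero polynomial in $G$, of degree at most $k2^N<p$. Choose $G$ at which it does not vanish. The vectors $(y_i)_{i\le N}$ then form an MDS code of dimension $k$.

Take $z$ uniform and let $b_i=\lfloor2y_i/p\rfloor$. The numbers $\lfloor1024x_j/p\rfloor$ take $10M$ bits in total, and they locate each $y_i/p$ in an arc of length $5/1024$. Since $y_i$ is uniform, they predict $b_i$ with error probability at most $10/1024+2/p<0.01$. With $h_2$ the binary entropy function,
$$H(b_1,\dots,b_N)\le10M+Nh_2(0.01)\le N/5.$$
By the chain rule, some $b_i$ has entropy at most $1/5$ given the others. Since $\min(q,1-q)\le h_2(q)/2$, it can be predicted from them with error probability at most $1/10$. ∎
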